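\documentclass{amsart}
\usepackage{amssymb,amsmath,a4wide}
\usepackage{hyperref}

\newcommand{\aff}{\mathbb{A}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\sheaf}{\mathcal{O}}
\newcommand{\scrS}{\mathcal{S}}
\newcommand{\scrU}{\mathcal{U}}
\newcommand{\ida}{\mathfrak{a}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\title{The isomorphism problem for normal affine surfaces}
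\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm which decides whether two normal affine surfaces over the algebraic numbers are isomorphic. Apart from surfaces carrying a distinguished fibration by lines or punctured lines, we show that isomorphic surfaces admit an isomorphism whose degree is bounded in terms of the dual graphs of their curves at infinity. For the fibred surfaces there is no such bound, and we reduce the problem to linear relations in Jacobians and in the multiplicative group. It also follows that the Blanc--Dubouloz graph of $\aff^1$-fibrations of a Gizatullin surface has finite diameter.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the following question in dimension two. Throughout, $k$ is the field of algebraic numbers.

\begin{question}\label{question}
Is there an algorithm which, given equations for two affine varieties over $k$, decides whether they are isomorphic?
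\end{question}

The question is raised e.g.\ in \cite{SY} and \cite{Poo}. It is easy for smooth curves, since these have canonical completions. For projective schemes, Yasuda \cite{Yas} treats dimension one, smooth varieties with big canonical or anticanonical class, and K3 surfaces with finite automorphism group. Truong \cite{Tru} shows that the existence of an isomorphism of {\em given} degree is decidable. An affine surface, however, may have infinitely many minimal completions and automorphisms of arbitrarily large degree. Isomorphism classes have been determined in particular families of affine surfaces (see e.g.\ \cite{DG}, \cite{BD} and recently \cite{CH}), and deformation equivalence of affine ruled surfaces is described in \cite{FKZ2}. To our knowledge Question \ref{question} has remained open even for smooth affine surfaces. Our first main result answers it for all normal ones, with arbitrary singularities.

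\begin{thm}\label{main}
There is an algorithm which, given two normal affine surfaces $X$ and $X'$ over $k$, decides whether they are isomorphic, and if so produces an isomorphism.
\end{thm}

Let $V$ be a minimal completion of $X$ with boundary $D$ (see Sections \ref{background} and \ref{essential-section}). Call a component of $D$ {\em essential} if it is not rational or meets the rest of $D$ in at least three points. If there are essential components, the others form disjoint chains. Such a chain is a {\em twig} or a {\em bridge} according as it meets the essential components in one point or in two. Exactly one of the following holds:
\begin{enumerate}
\item[(I)] $D$ is a chain of rational curves.
\item[(II)] $D$ is a cycle of rational curves.
\item[(III)] There are essential components, and all twigs and bridges are negative definite.
\item[(IV)] Some twig is not negative definite.
\item[(V)] All twigs are negative definite, but some bridge is not.
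\end{enumerate}
This {\em type} depends only on $X$. For $f\in\sheaf(X)$, let $\deg_V f\geq 0$ be the largest order of a pole of $f$ along a component of $D$. An isomorphism $\phi:X\to X'$ has {\em distortion at most $c$} if
\[
c^{-1}\deg_{V'}f\leq \deg_V\phi^*f\leq c\deg_{V'}f\qquad\text{for all } f\in\sheaf(X').
\]
Our second main result is a degree bound for the first three types.

\begin{thm}\label{bounded}
Let $V,V'$ be minimal completions of surfaces $X,X'$ of type (I), (II) or (III). From the dual graphs of the boundaries, weighted by self-intersection numbers and genera, one can compute $c$ with the following property: if $X\cong X'$, then there is an isomorphism of distortion at most $c$.
\end{thm}

In general no such bound exists, and the answer depends on arithmetic:

\begin{example}
Let $P$ be a point of infinite order on an elliptic curve with origin $O$. For a point $Q$ of the curve, take the ruled surface $\pp(\sheaf\oplus\sheaf(Q-O))$. Remove its two distinguished sections and the fibres over $O$ and $P$. This gives a smooth affine surface $X_Q$ of type (V), whose weighted graph is independent of $Q$. One has $X_Q\cong X_O$ iff $\sheaf(Q-O)$ is trivial away from $O$ and $P$, i.e.\ iff $Q=nP$ for some $n\in\zz$. The isomorphisms then involve a function with divisor $nP-Q-(n-1)O$, and their distortion grows with $|n|$.
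\end{example}

The most delicate case of Theorem \ref{bounded} is type (I), that of {\em Gizatullin surfaces}, whose minimal completions may have moduli. Blanc and Dubouloz \cite{BD} attach to such a surface a connected graph. Its vertices are the equivalence classes of $\aff^1$-fibrations over $\aff^1$, and its edges are given by reversions. The graph can be infinite, but our proof yields:

\begin{cor}\label{diameter}
The Blanc--Dubouloz graph of a Gizatullin surface has finite diameter, bounded in terms of the weighted graph of the boundary.
\end{cor}

\begin{rem}
Theorem \ref{main} decides in particular whether two plane projective curves have isomorphic complements. We make no claim about running time, and we do not treat non-normal surfaces.
\end{rem}

\subsection{Organization}
Section \ref{background} collects the results we quote. Section \ref{essential-section} studies essential curves at infinity, settles type (III), and constructs canonical fibrations in types (IV) and (V). The isomorphism problem for these fibrations is solved in Section \ref{fibred-section}. Cycles are treated in Section \ref{cycle-section}. Section \ref{chain-section} treats chains and completes the proofs.

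\subsection{Conventions}
Surfaces are irreducible. We use freely that normalizations, resolutions, blow-ups, contractions, intersection numbers, Riemann--Roch spaces and Puiseux expansions can be computed over $k$. We also use results stated over $\cc$; this is harmless, since varieties over $k$ which are isomorphic over $\cc$ are isomorphic over $k$.

\section{Background}\label{background}

\subsection{Completions}
A {\em completion} of a normal affine surface $X$ is a normal projective surface $V\supset X$ which is smooth along $D:=V\setminus X$, and such that $D$ is a normal crossing curve with smooth components. Singular points of $D$ are called {\em crossing points}. The curve $D$ is connected and is the support of an effective ample divisor \cite{Goo}. Any two completions are dominated by a third, obtained from each by blowing up points at infinity. We identify curves at infinity in different completions if they define the same valuation.

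If $W\to V$ is the blow-up of a point of $D$, then $\deg_V\leq\deg_W\leq2\deg_V$. We say that an isomorphism has {\em length at most $r$} if it extends to a composition of at most $r$ blow-ups and blow-downs between completions. Its distortion is then at most $2^r$.

\begin{lemma}[cf.\ \cite{Tru}]\label{elimination}
Given $V,V'$ and $c$, one can compute a finite system of polynomial equations over $k$ such that every solution gives an isomorphism $X\to X'$, and every isomorphism of distortion at most $c$ gives a solution.
\end{lemma}

\begin{proof}
Choose generators of $\sheaf(X)$ and $\sheaf(X')$, and let $d$ bound their degrees. Take their images as unknown elements of the finite dimensional spaces $H^0(V',cdD')$ and $H^0(V,cdD)$. The condition that these define mutually inverse homomorphisms is polynomial in the coefficients.
\end{proof}

\subsection{Linear relations}
The following is a standard consequence of Masser's bounds for generators of relation groups.

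\begin{thm}[\cite{Mas}]\label{masser}
Given finitely many elements of $k^*$, or finitely many points of the Jacobian of a curve over $k$, one can compute generators of the group of $\zz$-linear relations among them.
\end{thm}

\subsection{Anticanonical pairs}
An {\em anticanonical pair} is a smooth projective surface $Y$ with a cycle of rational curves $D=D_1+\dots+D_n\in|-K_Y|$. We take $n\geq3$, and the numbering is part of the data. Such a $Y$ is rational. Let $\Lambda\subset\pic Y$ be the orthogonal complement of the $D_i$. The {\em period} is the restriction map $\Lambda\to\pic^0D=k^*$, where the last identification uses the orientation of the cycle. Blowing up a crossing point changes neither $\Lambda$ nor the period.

\begin{thm}[{\cite[Theorem 1.8, Remark 1.10]{GHK2}}]\label{torelli}
Consider two anticanonical pairs whose boundaries support divisors of positive square. Assume that an isometry of their Picard lattices matches the classes $D_i$, the positive cones and the periods. Then the pairs are isomorphic.
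\end{thm}

\subsection{Gizatullin surfaces}\label{giz-background}

\begin{thm}[\cite{Giz}, \cite{Dub}]\label{gizatullin}
If a normal affine surface has two $\aff^1$-fibrations over affine curves with different general fibres, then it has a completion by a chain of rational curves.
\end{thm}

A completion is {\em standard of shape $\tau=(n_1,\dots,n_r)$} if its boundary is a chain of rational curves $F,C,E_1,\dots,E_r$ with self-intersections $0,-1,-n_1,\dots,-n_r$, where all $n_i\geq2$. (These are the $1$-standard pairs of \cite{BD}.) Every completion by a chain can be transformed into a standard one, or into $\pp^1\times\pp^1\supset\aff^1\times\gm$, by blow-ups and blow-downs which can be read off from its weighted graph \cite{DG}, \cite{FKZ1}. If $r=0$, then $V=\ff_1$ and $X=\aff^2$.

Let $r\geq1$. Then $|F|$ defines a $\pp^1$-fibration with a single degenerate fibre. This fibre contains the $E_i$ and all singular points of $X$, which are cyclic quotient singularities. Contracting its components other than $E_1$ gives a morphism $\eta:V\to\ff_1$ \cite[Section 1]{BD}. A {\em frame} is a basis $1,x,y$ of $H^0(V,F+C)$ such that $x$ defines the fibration and vanishes on $E_1$. It identifies $\ff_1\setminus(F\cup C)$ with $\aff^2$. The frames form a torsor under the connected group of maps $(x,y)\mapsto(\alpha x,\beta y+b_0+b_1x)$.

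\begin{thm}[{\cite[Sections 2 and 3]{BD}}]\label{BD}
Any two standard completions of $X$ are connected by a sequence of transformations of the following two kinds between standard completions.
\begin{enumerate}
\item {\em Fibred modifications}. These preserve the shape, restrict to isomorphisms of $\eta^{-1}(\aff^2)$, and are the lifts of the maps $(x,y)\mapsto(\alpha x,\beta y+b(x))$, $b\in k[x]$.
\item {\em Reversions}. There is exactly one for each point $\lambda\in F\setminus C$. It consists of the blow-up of $\lambda$, followed by blow-ups of crossing points and contractions in a pattern depending only on $\tau$. The new shape is $\bar\tau=(n_r,\dots,n_1)$, and the inverse of a reversion is a reversion.
\end{enumerate}
\end{thm}

\section{Essential curves at infinity}\label{essential-section}

The first lemma of this section is a form of the well known invariance of branching vertices (see \cite{FKZ1}). We start from an intrinsic definition.

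\begin{defn}
Let $E$ be a boundary component of some completion of $X$. A point of $E$ is {\em free} if in some completion containing $E$ it is not a crossing point. The curve $E$ is {\em essential} if it is not rational or has at least three points which are not free. A completion is {\em minimal} if no boundary component can be blown down so as to give a completion.
\end{defn}

\begin{lemma}\label{essential-lemma}
An essential curve is a component of every completion. In a minimal completion no crossing point is free, so the definition agrees with that of the introduction.
\end{lemma}

\begin{proof}
A curve at infinity which is not a component of $V$ is the last exceptional curve of a sequence of blow-ups of $V$. It is then rational with at most two crossing points, and so is not essential.

Let $p\in E$ be a crossing point in a minimal completion $V$ but not in a completion $V_1$. Let $W$ dominate both. The part of the boundary of $W$ attached to $E$ at $p$ is the exceptional tree of $W\to V_1$ over $p$. Its image $\Gamma$ in $V$ is a curve. Every curve contracted by $W\to V$ to a point of $\Gamma$ lies in the tree. Hence $V\dashrightarrow V_1$ is a morphism near $\Gamma$, and is there a composition of blow-ups over $p$. Its last exceptional curve can be blown down, contrary to minimality.
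\end{proof}

Assume essential curves exist. In any completion, call the connected components of the union of the inessential boundary curves {\em segments}. A blow-up replaces each segment by its preimage, and may create a new segment consisting of the exceptional curve. This changes neither the negative definiteness of a segment nor the points at which it meets the essential curves. So the segments which are not negative definite, with their points of attachment, do not depend on the completion. Neither does the first Betti number of the dual graph. Therefore the type depends only on $X$, and it can be read off from any minimal completion.

\begin{prop}\label{rigid}
Theorem \ref{bounded} holds for type (III).
\end{prop}

\begin{proof}
Let $E$ be the sum of the essential curves. Let $Z_0$ be the $\qq$-divisor supported on the segments such that $Z_0\cdot C=-E\cdot C$ for every inessential component $C$. Suppose $f\in\sheaf(X)$ has poles of order at most $m\geq0$ along $E$, and put $Z=-\sum_C\ord_C(f)\,C$. From $\operatorname{div}(f)\cdot C=0$ we get $Z\cdot C\geq-mE\cdot C$, i.e.\ $(Z-mZ_0)\cdot C\geq0$ for all $C$. By negative definiteness, $Z\leq mZ_0$. Hence $\deg_Vf\leq c_Vm$, where $c_V$ is the maximum of $1$ and the coefficients of $Z_0$. Isomorphisms preserve essential curves, so every isomorphism has distortion at most $\max(c_V,c_{V'})$.
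\end{proof}

\begin{lemma}\label{fibre-lemma}
Let $C_1,\dots,C_n$ be a twig or a bridge which is not negative definite, numbered so that $C_n$ meets an essential curve $C_{n+1}$. After blowing up crossing points and renumbering, an initial part $C_1\cup\dots\cup C_j$ is the support of a fibre $G$ of a $\pp^1$-fibration on $V$, in which $C_1$ and $C_j$ have multiplicity one.
\end{lemma}

\begin{proof}
Define $e_i\in\zz^2$ by
\begin{equation}\label{recursion}
e_0=(1,0),\qquad e_1=(0,1),\qquad e_{i-1}+e_{i+1}=-(C_i^2)\,e_i.
\end{equation}
Then $\det(e_i,e_{i+1})=1$, and the second coordinate $m_{i+1}$ of $e_{i+1}$ equals $\det(-C_a\cdot C_b)_{a,b\leq i}$. Let $j\geq1$ be the first index with $m_{j+1}\leq0$. Then $-e_0$ lies in the cone spanned by $e_j$ and $e_{j+1}$. Blowing up $C_i\cap C_{i+1}$ inserts the vector $e_i+e_{i+1}$. So after blow-ups and renumbering, $e_{j+1}=-e_0$.

Now $G=\sum_{i\leq j}m_iC_i$ is orthogonal to its components, and $m_1=m_j=1$. If $j>1$, the first component with maximal $m_i$ is a $(-1)$-curve, and contracting it gives a chain of the same kind. Thus $G$ contracts to a smooth rational curve of square zero, which is a fibre of a $\pp^1$-fibration.
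\end{proof}

\begin{prop}\label{canonical}
If $X$ has type (IV) or (V), one can compute a finite non-empty set of fibrations $\pi:X\to B$ onto affine curves, such that isomorphisms of surfaces match these sets. The general fibre is $\aff^1$ in type (IV) and $\gm$ in type (V).
\end{prop}

\begin{proof}
Apply Lemma \ref{fibre-lemma}. The base $B=\pi(X)$ is affine, since $G$ lies at infinity. For a twig, $G$ meets the rest of $D$ once, so the general fibre is $\aff^1$. This fibration is unique by Theorem \ref{gizatullin} and Lemma \ref{essential-lemma}.

For a bridge, $G$ meets the rest of $D$ transversally at two distinct points. We get a $\gm$-fibration $\pi_p$ for each of the two points of attachment $p$, by letting $C_1$ be the curve through $p$. We must show that $\pi_p$ does not depend on the completion.

Let $G,G'$ arise from two completions, and pull them back to a common completion $W$. In $W$ the segment is a tree, with a unique path joining its two points of attachment. The support of $G$ is the part of this tree on the side of $p$ of the curve $C_{j+1}$, which lies on the path or is the essential curve at its end. The same holds for $G'$. So one support contains the other. Therefore $G\cdot G'=0$, and the fibrations coincide.
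\end{proof}

\section{Isomorphisms of fibred surfaces}\label{fibred-section}

\begin{prop}\label{fibred}
Let $\pi:X\to B$ and $\pi':X'\to B'$ be fibrations as in Proposition \ref{canonical}. One can decide whether some isomorphism $X\to X'$ carries the fibres of $\pi$ to those of $\pi'$.
\end{prop}

Let $K=k(B)$. There are three cases, and we may assume that $\pi$ and $\pi'$ belong to the same one.
\begin{enumerate}
\item[(a)] The generic fibre is $\spec K[y]$.
\item[(b)] The generic fibre is $\spec K[y,y^{-1}]$.
\item[(c)] The two points at infinity of the generic fibre are conjugate over a quadratic extension $\tilde K$ of $K$.
\end{enumerate}
In case (c) we replace $K$ by $\tilde K$, and $B,X$ by their normalizations in the corresponding extensions. Let $\iota$ be the Galois involution. The original generic fibre has a rational point by Tsen's theorem. Normalizing $y$ to be $1$ there, we are in case (b) with $\iota(y)=1/y$, and we look for isomorphisms commuting with $\iota$. Note that $\iota$ exchanges two points at infinity of $B$, because $G$ meets the horizontal boundary curve at two distinct points.

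Once the bases are identified, an isomorphism of generic fibres has the form
\begin{equation}\label{ansatz}
y'=ay+b,\qquad a\in K^*,\ b\in K.
\end{equation}
In cases (b) and (c) we have $b=0$, and we must run the argument twice, the second time with $1/y$ in place of $y$. In case (c), commuting with $\iota$ means $a\,\iota(a)=1$.

Let $t\in B$, and let $z$ be a local parameter at $t$. The valuation of a component of $\pi^{-1}(t)$ is proportional to
\[
f(y)\mapsto\ord_z f(\varphi(z)+\xi z^r),
\]
where $\varphi$ is a Puiseux polynomial, $r\in\qq$ and $\xi$ is an indeterminate \cite[Chapter 4]{FJ}. The data $(\varphi,r)$ can be read off from the Puiseux expansions of general curvettes of the component; see \cite[Sections 2.2 and 3]{Mon}. Giving the valuation is equivalent to giving the disc of Puiseux series
\[
\Delta(\varphi,r)=\{\psi:\ord_z(\psi-\varphi)\geq r\}
\]
up to conjugacy. Let $S_t$ be the finite set of discs belonging to the components of $\pi^{-1}(t)$, conjugates included. Outside a computable finite subset of $B$ we have $S_t=\{\Delta(0,0)\}$.

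By normality, $\sheaf(X)$ consists of the functions on the generic fibre which are regular along all components of fibres. Hence
\begin{equation}\label{criterion}
\text{\eqref{ansatz} extends to an isomorphism $X\to X'$}\iff aS_t+b=S'_t\ \text{ for all }t\in B.
\end{equation}

\begin{proof}[Proof of Proposition \ref{fibred}]
Let $T$ be the set of $t\in B$ such that no choice of the coordinate $y$ makes $S_t=\{\Delta(0,0)\}$. It is finite, computable, and preserved by isomorphisms.

\medskip\noindent{\bf Case 1: we are in case (a) or (b), and $B\setminus T$ is $\aff^1$ or $\gm$.}
We may assume the same of $B'\setminus T'$. Since $\pic(B\setminus T)=0$, we can choose $y$ so that $S_t=\{\Delta(0,0)\}$ for all $t\notin T$, and likewise $y'$. If $T$ is empty, then $X$ is $B\times\aff^1$ or $B\times\gm$, and the answer is immediate.

Otherwise $B=\aff^1$ and $T=\{0\}$, and an isomorphism has the form
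\[
z'=\alpha z,\qquad y'=\beta z^my+b(z),\qquad b\in k[z,z^{-1}].
\]
Fix a bijection $\Delta(\varphi_i,r_i)\mapsto\Delta(\varphi'_i,r'_i)$ from $S_0$ to $S'_0$. Then \eqref{criterion} says that
\[
m=r'_i-r_i,\qquad \ord_z\bigl(\beta z^m\varphi_i(z)+b(z)-\varphi'_i(\alpha z)\bigr)\geq r'_i\qquad\text{for all } i.
\]
This determines $m$, bounds $\ord_zb$ from below, and does not involve the terms of $b$ of order at least $\max r'_i$. We are left with finitely many polynomial equations in $\beta$, a root of $\alpha$, and finitely many coefficients of $b$. Their solvability with $\alpha\beta\neq0$ is decidable.

\medskip\noindent{\bf Case 2: all other cases.}
Now only finitely many isomorphisms $B\to B'$ map $T$ to $T'$ (and commute with $\iota$ in case (c)), and we can list them. Indeed, either $B\setminus T$ is hyperbolic, or we are in case (c) with $B=\gm$ and $\iota$ exchanging $0$ and $\infty$; such an involution has finite centralizer. Fix one of these isomorphisms and identify $B$ with $B'$.

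Let $T_1$ be a finite set outside which $S_t=S'_t=\{\Delta(0,0)\}$. For $t\notin T_1$, condition \eqref{criterion} says that $\ord_ta=0$ and $\ord_tb\geq0$. For each $t\in T_1$, fix one of the finitely many bijections $S_t\to S'_t$. The condition at $t$ becomes
\begin{equation}\label{local}
\ord_za=r'_i-r_i,\qquad\ord_z(a\varphi_i+b-\varphi'_i)\geq r'_i\qquad\text{for all }i.
\end{equation}

In case (a) we eliminate $b$. As $B$ is affine, a function regular on $B\setminus T_1$ can be prescribed to any finite order at the points of $T_1$. So it suffices to solve \eqref{local} with $b\in k((z))$, for each $t$ separately. We need a Laurent series lying in all the discs $\Delta(\varphi'_i-a\varphi_i,r'_i)$. Let $r'_1$ be maximal, and write $\{\varphi\}$ for the sum of the terms of $\varphi$ with non-integral exponent. A solution exists iff the first disc lies in the others and contains a Laurent series, i.e.\ iff
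\[
\ord_z\bigl(a(\varphi_i-\varphi_1)-(\varphi'_i-\varphi'_1)\bigr)\geq r'_i\ \text{ for all } i,\qquad
\ord_z\bigl(a\{\varphi_1\}-\{\varphi'_1\}\bigr)\geq r'_1.
\]

Thus in all cases the order of $a$ is prescribed at every point of $B$, and there remain finitely many conditions of the form $\ord_z(a\psi-\psi')\geq\rho$. Each of these is empty, or is impossible, or prescribes finitely many initial terms of $a$.

By Theorem \ref{masser}, we can determine all ways of completing the prescribed divisor on $B$ to a principal divisor on the projective model of $B$. If there is none, there is no $a$. Otherwise we compute $a_0\in K^*$ and units $u_1,\dots,u_q$ on $B$ such that the functions with the prescribed orders are
\[
a=\gamma\,a_0u_1^{n_1}\cdots u_q^{n_q},\qquad\gamma\in k^*,\quad n=(n_1,\dots,n_q)\in\zz^q.
\]
At a point $t$, expand each $f\in K^*$ as
\[
f=c_0(f)\,z^{\ord f}\exp\bigl(c_1(f)z+c_2(f)z^2+\cdots\bigr).
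\]
Then $c_0$ is multiplicative and $c_1,c_2,\dots$ are additive. Prescribing initial terms of $a$ therefore amounts to linear equations in $n$ with coefficients in $k$, and to equations
\begin{equation}\label{multiplicative}
\gamma^d\lambda_0\lambda_1^{n_1}\cdots\lambda_q^{n_q}=1\qquad(\lambda_i\in k^*)
\end{equation}
with $d=1$. In case (c), the condition $a\,\iota(a)=1$ says that $a\,\iota(a)$ has trivial divisor and has leading coefficient $1$ at one point. This adds linear equations in $n$ and one equation \eqref{multiplicative} with $d=2$.

Eliminating $\gamma$ leaves linear equations and multiplicative relations in $n$ alone. By Theorem \ref{masser}, each of them is either unsolvable or defines a computable coset of a subgroup of $\zz^q$. It is decidable whether these cosets meet.
\end{proof}

\section{Cycles of rational curves}\label{cycle-section}

Let $X$ have type (II). After blowing up crossing points, we may assume that $D=D_1+\dots+D_n$ is a cycle with $n\geq3$. Let $Y$ be the minimal resolution of $V$, and let $A$ be an ample divisor on $V$ supported on $D$.

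\begin{lemma}
$(Y,D)$ is an anticanonical pair.
\end{lemma}

\begin{proof}
The Albanese map of $Y$ contracts $D$. As $A$ is nef and big, the Hodge index theorem shows that this map is constant. So $H^1(Y,K_Y)=0$, and a nowhere vanishing section of $\omega_D$ lifts to a section of $K_Y+D$. Its zero divisor $Z$ is disjoint from $D$, and hence is exceptional over $V$. For each exceptional curve $\Gamma$ we have $Z\cdot\Gamma=K_Y\cdot\Gamma\geq0$. Thus $Z^2\geq0$, and $Z=0$.
\end{proof}

We describe the completions of $X$ by cycles through the integral affine structure used in \cite{GHK1}. Let $\scrU$ be the universal cover of $\rr^2\setminus\{0\}$. The lifts to $\scrU$ of elements of $SL_2(\zz)$ form a group $B_3$, isomorphic to the braid group on three strands.

Extend the numbering of the $D_i$ periodically, and define $e_i$, $i\in\zz$, by \eqref{recursion} with $D_i$ in place of $C_i$. Lift these vectors to $\scrU$ so that each follows the previous one by a positive angle less than $\pi$. This gives a sequence $\Sigma=(e_i)$, and a unique $\mu\in B_3$ with $\mu e_i=e_{i+n}$ for all $i$.

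\begin{lemma}
The cones spanned by consecutive vectors of $\Sigma$ cover $\scrU$.
\end{lemma}

\begin{proof}
Otherwise their union is a sector containing no fixed ray of $\mu$ and having a boundary ray, which is fixed. Since $\mu$ commutes with the half-turn, the sector has angle at most $\pi$. Then $\det(e_i,e_j)>0$ for all $i<j$, so every finite part of the periodic chain $(D_i)_{i\in\zz}$ is negative definite. Applying this to $m$ consecutive copies of $A$ gives $mA^2+O(1)<0$ for all $m$, which is absurd.
\end{proof}

By a {\em fan} we mean a $\mu$-invariant subdivision of $\scrU$ into unimodular cones, with at least three cones per period. Any two fans have a common refinement, obtained from each by repeatedly inserting the orbit of the sum of two consecutive vectors. Such an insertion corresponds to blowing up a crossing point. Hence every fan $\Sigma_1$ defines a completion $V(\Sigma_1)$ of $X$. The number of blow-ups and blow-downs leading from $V$ to $V(\Sigma_1)$ can be computed from $\Sigma$ and $\Sigma_1$.

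Every completion $V_1$ of $X$ by a cycle with at least three components arises in this way. Indeed, the boundary of a completion dominating $V$ and $V_1$ contains a unique cycle. The curves of this cycle are extracted from $V$, and also from $V_1$, by blowing up crossing points only.

Let $N$ be the centralizer of $\mu$ in $B_3$. For $\gamma\in N$, put $V_\gamma=V(\gamma\Sigma)$, and number its boundary by the vectors $\gamma e_i$. It has the same self-intersection numbers as $V$, and $(V_\gamma)_{\gamma'}=V_{\gamma\gamma'}$. So $N$ acts transitively on the set of isomorphism classes of the $V_\gamma$, regarded as surfaces with numbered boundary.

\begin{lemma}\label{finite-orbit}
This set has at most $\kappa$ elements, where $\kappa$ is computable from the numbers $D_i^2$.
\end{lemma}

\begin{proof}
Let $\Pi\subset\pic Y$ be spanned by the $D_i$. Since $A\in\Pi$, the lattice $\Lambda=\Pi^\perp$ is negative definite, and $\Pi$ is non-degenerate. So $\Pi$ is the quotient of $\bigoplus\zz D_i$ by the radical of the intersection form, and depends only on the $D_i^2$. Let $d$ be the absolute value of its discriminant. As $\pic Y$ is unimodular, the discriminant of $\Lambda$ is at most $d$ in absolute value.

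Let $Y_\gamma$ be the minimal resolution of $V_\gamma$. The lattice $\Pi$, the lattice $\Lambda$ and the period are the same for all $Y_\gamma$. The lattice $\pic Y_\gamma$ lies between $\Pi\oplus\Lambda$ and its dual, so there are at most $\kappa=2^{d^2}$ possibilities for it. If $\gamma$ and $\gamma'$ give the same one, we obtain an isometry which is the identity on $\Pi\oplus\Lambda$. It fixes $A$, and so preserves the positive cone. By Theorem \ref{torelli}, $Y_\gamma\cong Y_{\gamma'}$ as pairs. Contracting the curves disjoint from the boundary gives $V_\gamma\cong V_{\gamma'}$.
\end{proof}

\begin{prop}\label{cycle}
Theorem \ref{bounded} holds for type (II).
\end{prop}

\begin{proof}
Define $\Sigma'$ and $\mu'$ from $V'$, once for each orientation of its boundary. If $X\cong X'$, then for one of the orientations $V'\cong V(g\Sigma')$, where $g\in B_3$ and $g\mu'g^{-1}=\mu$.

In $B_3$, conjugacy is decidable \cite{Gar}, and finite generating sets of centralizers are computable \cite{FG}. So we can compute one $g_0$ with $g_0\mu'g_0^{-1}=\mu$, and generators of $N$. Then $g=\gamma g_0$ with $\gamma\in N$. By Lemma \ref{finite-orbit}, $V_\gamma\cong V_{\gamma_0}$ for a word $\gamma_0$ of length less than $\kappa$ in the generators and their inverses. Hence
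\[
V'\cong V_\gamma(g_0\Sigma')\cong V_{\gamma_0}(g_0\Sigma')=V(\gamma_0g_0\Sigma').
\]
The fan $\gamma_0g_0\Sigma'$ belongs to a finite list computed from the two weighted graphs. This bounds the length of some isomorphism $X\to X'$.
\end{proof}

\section{Chains of rational curves}\label{chain-section}

Let $X$ have type (I). By Section \ref{giz-background}, it suffices to bound the length of an isomorphism between standard completions of shapes with $r\geq1$. (The surfaces $\aff^2$ and $\aff^1\times\gm$ need no argument.) We encode these completions by points of a Hilbert scheme. We then argue as in the classical proof that a subgroup generated by irreducible constructible sets through the identity is reached by products of bounded length.

For each shape $\tau$ under consideration, fix positive coefficients such that the corresponding combination $A$ of boundary curves has positive intersection with each of them. Then $A$ is ample on every standard completion $V$ of shape $\tau$. Write $\eta^*\eta_*A=A+Z$. The divisor $-Z$ is $\eta$-ample, so $Z$ is effective. Given a frame, we obtain an ideal of finite colength
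\[
\ida:=\eta_*\sheaf_V(-Z)\subset k[x,y],
\]
whose zeros lie on the line $x=0$.

\begin{lemma}\label{ideal}
\mbox{}
\begin{enumerate}
\item The shape $\tau$ and the ideal $\ida$ determine $(V,D)$.
\item The colength $\ell(\tau)$ of $\ida$ depends only on $\tau$, and is computable.
\item A flat projective family of framed standard completions of shape $\tau$ defines a morphism from its base to $H_\tau:=\operatorname{Hilb}^{\ell(\tau)}(\aff^2)$.
\item Let $G_\tau$ be the group of maps $(x,y)\mapsto(\alpha x,\beta y+b(x))$ with $\deg b\leq\ell(\tau)$. The completions obtained from $V$ by fibred modifications are, up to isomorphism, those with ideal $g\ida$, $g\in G_\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
The singularities of $V$ are rational. By \cite[Theorem 12.1]{Lip}, applied on a resolution, $\ida\sheaf_V=\sheaf_V(-Z)$ and $R^1\eta_*\sheaf_V(-Z)=0$. So $V$ is the normalized blow-up of $\ida$ in $\ff_1$, and $D$ is the support of $\eta^*\eta_*A-Z$, where $\eta_*A$ is determined by $\tau$. This proves (1).

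The vanishing of $R^1$ shows that the colength is $\chi(\ff_1,\eta_*A)-\chi(V,A)$. By Riemann--Roch this depends only on $\tau$, which gives (2). It also shows that in a family $\eta_*\sheaf(-Z)$ commutes with base change. Its inclusion into the structure sheaf is injective on each fibre, so the quotient is flat. This gives (3).

Finally, $\ida$ depends only on $\eta^{-1}(\aff^2)$ and the curves $E_i$ on it. So the modification induced by $g$ replaces $\ida$ by $g\ida$. We have $x^{\ell(\tau)}\in\ida$, and therefore the maps $(x,y)\mapsto(x,y+x^{\ell(\tau)}p(x))$ preserve $\ida$. This proves (4).
\end{proof}

Let $H$ be the disjoint union of $H_\tau$ and $H_{\bar\tau}$ (a single copy if $\tau=\bar\tau$), and put $\ell=\max(\ell(\tau),\ell(\bar\tau))$. Then $\dim H\leq2\ell$ \cite{Fog}.

\begin{defn}
A {\em step} from a framed standard completion consists of a fibred modification as in Lemma \ref{ideal}(4), then a reversion at any point of $F\setminus C$, and then any choice of frame. Let $\scrS_0(V)\subset H$ be the set of ideals of $V$ in all its frames. Let $\scrS_{n+1}(V)$ be the set of ideals obtained by one step from those in $\scrS_n(V)$.
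\end{defn}

A reversion followed by its inverse shows that $\scrS_n\subset\scrS_{n+2}$. In the same way, a fibred modification alone is realized by two steps. By Theorem \ref{BD} and Lemma \ref{ideal},
\begin{equation}\label{all}
\textstyle\bigcup_n\scrS_n(V)\ \text{ is the set of ideals of all framed standard completions of $X$.}
\end{equation}

\begin{lemma}\label{stabilization}
Each $\scrS_n$ is constructible, and is contained in the closure of $\scrS_{4\ell}\cup\scrS_{4\ell+1}$.
\end{lemma}

\begin{proof}
We construct smooth irreducible varieties $P_n$ carrying families of framed standard completions, together with surjections $P_{n+1}\to P_n$. The members over the fibre of $p\in P_n$ will be exactly the results of one step from the member over $p$.

Let $P_0$ be the variety of frames of $V$. Given the family over $P_n$, say of shape $\tau$, we proceed in three stages.
\begin{itemize}
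\item Over $P_n\times G_\tau$, transport $\eta^{-1}(\aff^2)$ by $g\in G_\tau$, and glue it to the complement in $\ff_1$ of the zeros of $g\ida$.
\item Over $P_n\times G_\tau\times\aff^1$, perform the reversion at $\lambda\in\aff^1=F\setminus C$. This is a fixed pattern of blow-ups of sections and contractions of families of $(-1)$-curves in the boundary.
\item Let $P_{n+1}$ be the bundle of frames of the resulting family. The spaces $H^0(F)$ and $H^0(F+C)$ have constant dimensions $2$ and $3$, so this is a principal bundle under a connected group.
\end{itemize}
All these families are projective, because $A$ is relatively ample. By Lemma \ref{ideal} we get morphisms $h_n:P_n\to H$ with image $\scrS_n$. So $\scrS_n$ is constructible and its closure $Z_n$ is irreducible.

Suppose $Z_n=Z_{n+2}$. Choose a dense open subset $O$ of $Z_n$ contained in $\scrS_n$, and hence in $\scrS_{n+2}$. The preimages of $h_n^{-1}(O)$ in $P_{n+1}$ and of $h_{n+2}^{-1}(O)$ in $P_{n+3}$ are dense open sets. They have the same image in $H$, namely the set of ideals obtained by one step from $O$. Hence $Z_{n+1}=Z_{n+3}$, and by induction $Z_m=Z_{m+2}$ for all $m\geq n$.

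The irreducible closed sets $Z_0\subset Z_2\subset\cdots$ have dimension at most $2\ell$. So $Z_n=Z_{n+2}$ for some even $n\leq4\ell$, and the lemma follows.
\end{proof}

\begin{prop}\label{chain}
Theorem \ref{bounded} holds for type (I), and Corollary \ref{diameter} holds.
\end{prop}

\begin{proof}
Let $V,V'$ be standard completions of isomorphic surfaces, with $V$ of shape $\tau$. Then $V'$ has shape $\tau$ or $\bar\tau$. By \eqref{all} and Lemma \ref{stabilization}, the constructible sets
\[
\scrS_{4\ell}(V)\cup\scrS_{4\ell+1}(V)\qquad\text{and}\qquad\scrS_{4\ell}(V')\cup\scrS_{4\ell+1}(V')
\]
have the same closure. Therefore they meet. So at most $4\ell+1$ steps from $V$, and at most $4\ell+1$ steps from $V'$, lead to isomorphic completions.

A step moves along one edge of the Blanc--Dubouloz graph, whose diameter is thus at most $8\ell+2$. A fibred modification with $\deg b\leq\ell$ is a product of at most $2\ell$ elementary transformations, and so has length at most $4\ell$. The length of a reversion is bounded by a number $\rho$ computable from $\tau$. Hence there is an isomorphism of length at most $(8\ell+2)(4\ell+\rho)$.
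\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{bounded}]
Theorem \ref{bounded} is the union of Propositions \ref{rigid}, \ref{cycle} and \ref{chain}. For Theorem \ref{main}, compute minimal completions of $X$ and $X'$ and read off their types. If the types differ, the surfaces are not isomorphic.

For types (I), (II) and (III), compute $c$ as in Theorem \ref{bounded}. Then $X\cong X'$ iff the system of Lemma \ref{elimination} has a solution, which is decidable. For types (IV) and (V), fix one of the fibrations of $X$ given by Proposition \ref{canonical}. Apply Proposition \ref{fibred} to it and to each of the finitely many fibrations of $X'$. When the answer is affirmative, an isomorphism is found by applying Lemma \ref{elimination} with $c=1,2,\dots$
\end{proof}

\end{document}
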